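# RAKHMANOV'S THEOREM FOR CHEBYSHEV AND ORTHOGONAL POLYNOMIALS IN THE COMPLEX PLANE

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ratio asymptotics are established for the weighted Chebyshev polynomials, the orthogonal polynomials, and the other $L^p$ extremal polynomials, $1\le p\le\infty$, of any continuum whose boundary has finite length. The weight is only required to be positive almost everywhere. Thus Rakhmanov's theorem holds on every rectifiable curve or arc, in each of these norms. The comparative asymptotics of Máté, Nevai and Totik are obtained in the same generality.

## 1. Introduction and main results

Let $K\subset\mathbb C$ be a continuum, not a single point, such that $\Omega:=\overline{\mathbb C}\setminus K$ is connected. Let $\Phi$ map $\Omega$ conformally onto $\mathbb D^*:=\{w\in\overline{\mathbb C}:|w|>1\}$, with $\Phi(z)=z/\operatorname{cap}(K)+O(1)$ at infinity, and let $\Psi:=\Phi^{-1}$. We assume throughout that $\Gamma:=\partial K$ has finite length. For instance, $K$ may be a closed Jordan domain with rectifiable boundary, a rectifiable arc, or a tree made of such arcs. We write $ds$ for length on $\Gamma$ and $\omega$ for the equilibrium measure of $K$.

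Fix $1\le p\le\infty$. If $p<\infty$, let $\mu$ be a finite positive Borel measure on $K$ and put
$$\|F\|:=\Big(\int|F|^p\,d\mu\Big)^{1/p}.$$
If $p=\infty$, let $W\ge0$ be a bounded upper semicontinuous function on $\Gamma$ and put
$$\|F\|:=\max_\Gamma W|F|,\qquad d\mu:=W\,ds .$$
(Any bounded weight gives the same norm on polynomials as its upper regularization.) In both cases $\mu'$ denotes the density, with respect to $ds$, of the absolutely continuous part of $\mu$. Our only hypothesis on the norm is the Erdős condition
$$\mu'>0\quad\text{almost everywhere on }\Gamma. \tag{1.1}$$
Let $T_n$ be a monic polynomial of degree $n$ of least norm (any one, if there are several), and let
$$t_n:=\frac{\|T_n\|}{\operatorname{cap}(K)^n}.$$

For $p=\infty$ and $W\equiv1$ these are the Chebyshev polynomials of $K$. In this case Andrievskii [2] proved that $t_n=O(\log n)$ on any finite union of continua, and that $t_n=O(1)$ if the components are quasidisks or quasiconformal arcs. For $p=2$ the $T_n$ are the monic orthogonal polynomials of $\mu$.

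Strong asymptotics for both families go back to Szegő and Widom [22]. For recent progress see [6], [7] and the survey [18]. That theory concerns sufficiently smooth boundaries and weights which satisfy Szegő's condition $\int\log\mu'\,d\omega>-\infty$; see also [1] for real sets. Without this condition $t_n\to0$ already on the circle, and one asks instead for the ratio of consecutive polynomials.

The central result here is Rakhmanov's theorem [16]: if $p=2$ and $\Gamma$ is a circle or an interval, then (1.1) implies that $T_{n+1}/T_n$ converges in $\Omega$. It was carried over to circular arcs by Bello Hernández and López Lagomasino [4]. Denisov [8] and Remling [17] extended it to more general measures on the real line. These proofs rest on the recurrence relations available on the line and the circle, which have no counterpart on a general curve or for $p\ne2$. By another method, Simanek [19] obtained ratio asymptotics for regular measures on the disk along a sequence of density one.

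We prove that neither the special geometry nor the Hilbert norm is needed.

**Theorem 1.** *Let $1\le p\le\infty$ and let (1.1) hold. Then*
$$\lim_{n\to\infty}\frac{t_{n+1}}{t_n}=1 .$$
*Each compact subset of $\Omega$ is free of zeros of $T_n$ for large $n$, and*
$$\frac{T_{n+1}(z)}{\Phi(z)\,T_n(z)}\to\operatorname{cap}(K)\quad\text{locally uniformly in }\Omega .$$
*If $p<\infty$ and $\mu$ is carried by $\Gamma$, then $\|T_n\|^{-p}|T_n|^p\,d\mu\to d\omega$ in the weak-star sense.*

To our knowledge, Theorem 1 is new for orthogonal polynomials even on a general analytic curve, and for $p\neq2$ it is new even on the circle and the interval.

Condition (1.1) cannot be allowed to fail on a set of small length. Indeed, for a weight living on a proper subarc of the unit circle, the theorem applied to that subarc shows that $\|T_{n+1}\|/\|T_n\|$ tends to a number less than $1$. Nor can connectedness be dropped: on two symmetric intervals the Chebyshev factors $t_{2n}$ and $t_{2n+1}$ have different limits (see [18]).

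Our second result describes how the polynomials respond to a change of weight. Let $V$ be a Borel function on $K$, bounded above and below by positive constants. If $p=\infty$, assume also that $VW$ is upper semicontinuous. Denote by $T_n^V$ and $t_n^V$ the above quantities for the norm $F\mapsto\|VF\|$. Let $S_V$ be the outer function in $\Omega$ with $|S_V|=V$ almost everywhere on $\Gamma$ and $S_V(\infty)>0$.

**Theorem 2.** *Let $1\le p\le\infty$ and let (1.1) hold. Then*
$$\lim_{n\to\infty}\frac{t_n^V}{t_n}=S_V(\infty)=\exp\int\log V\,d\omega ,$$
*and $T_n^V/T_n\to S_V(\infty)/S_V$ locally uniformly in $\Omega$.*

For orthogonal polynomials on the circle this is due to Máté, Nevai and Totik [12].

The proof multiplies a polynomial by the Cauchy transform of the dual extremal measure. The product is a Cauchy transform of a measure of bounded mass, however large the polynomial is where the weight is small. In Section 3 we estimate this product sharply at distance about $1/n$ from most boundary points. In Section 4 we show that the remaining points do not affect the limit.

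Several ingredients are borrowed. Dual extremal measures are classical, and are used for arcs in [6]. Local analysis at Lebesgue points on the scale $1/n$ appears in [13] and [11]. From [2] we take the use of the Dzjadyk kernel. Section 4 relies on Vitushkin's localization, on Tolsa's semiadditivity theorem [20], and on an argument of Khinchin–Ostrowski type.

The letters $c,c_1,\dots$ stand for positive constants independent of $n$; their other dependence is indicated where it matters. The relation $a\preceq b$ means $a\le cb$, and $a\asymp b$ means that both $a\preceq b$ and $b\preceq a$. Further, $|X|$ is the length of a set $X$, $d(z,X)$ is the distance from $z$ to $X$, $D(z,r)$ is an open disk, $\mathbb T$ is the unit circle, and $\mathbf P_n$ is the space of polynomials of degree at most $n$.

## 2. The boundary and the dual extremal measures

From now on $\operatorname{cap}(K)=1$, so that $t_n=\|T_n\|$. We treat both theorems together; for Theorem 1 take $V\equiv1$. Put $\mu_V:=V^p\mu$ if $p<\infty$ and $\mu_V:=V\mu$ if $p=\infty$.

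Since $|\Gamma|<\infty$, the following facts hold (see [15, Chapters 2, 6, 10]). The map $\Psi$ is continuous up to $\mathbb T$, and $\Psi(\mathbb T)=\Gamma$. The derivative $\Psi'$ belongs to the Hardy space $H^1$ of $\mathbb D^*$ and has nonzero angular limits almost everywhere. For Borel $F\ge0$,
$$\int_{\mathbb T}F(\xi)|\Psi'(\xi)|\,|d\xi|=\int_\Gamma\sum_{\Psi(\xi)=x}F(\xi)\,ds(x). \tag{2.1}$$
In particular, images and preimages of sets of small length have small length. By Koebe's theorem,
$$d(\Psi(w),K)\ge\tfrac14(|w|-1)|\Psi'(w)|. \tag{2.2}$$

For $\xi\in\mathbb T$, $\delta>0$ and $t\in\mathbb C$, let
$$\Delta(\xi):=\{w:|w-\xi|<2(|w|-1)\}\cup\{\infty\},\qquad \Pi_\delta(t):=\frac{\delta}{\pi(|t|^2+\delta^2)}.$$
For a finite complex measure $\sigma$, let
$$\mathcal C\sigma(z):=\int\frac{d\sigma(\zeta)}{z-\zeta},\qquad 
\mathcal C_*\sigma(z):=\sup_{r>0}\Big|\int_{|\zeta-z|>r}\frac{d\sigma(\zeta)}{z-\zeta}\Big|,\qquad
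\mathcal M\sigma(z):=\sup_{r>0}\frac{|\sigma|(D(z,r))}{r}.$$
At almost every $x\in\Gamma$ there is an approximate tangent. Let $\tau(x)$ be either of its unit vectors. Denote by $\sigma^{n,x}$ the image of $n\sigma$ under the map $\zeta\mapsto n(\zeta-x)/\tau(x)$, and by $dt$ Lebesgue measure on $\mathbb R$.

**Lemma 1.** *For every $\eta>0$ there is a compact set $\Gamma_*\subset\Gamma$ such that $E_*:=\mathbb T\cap\Psi^{-1}(\Gamma_*)$ satisfies $|\mathbb T\setminus E_*|<\eta$ and the following hold, with constants depending on $\Gamma_*$.*

*(i) $\Psi'(r\xi)\to\Psi'(\xi)$ as $r\downarrow1$, uniformly on $E_*$, and $|\Psi'|\asymp1$ on $\bigcup_{\xi\in E_*}\Delta(\xi)$.*

*(ii) $\mu'$ and $V$ are continuous and positive on $\Gamma_*$. As $n\to\infty$, the measures $(ds)^{n,x}$, $\mu^{n,x}$, $\mu_V^{n,x}$ converge vaguely to $dt$, $\mu'(x)\,dt$, $\mu_V'(x)\,dt$, uniformly for $x\in\Gamma_*$.*

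*(iii) Each $x\in\Gamma_*$ has one or two preimages $\xi\in\mathbb T$. For them $\xi\Psi'(\xi)=\pm i\tau(x)|\Psi'(\xi)|$, with opposite signs if there are two.*

*(iv) For every finite complex measure $\sigma$ and every $M>0$,*
$$\big|\{\xi\in E_*:(\mathcal C_*\sigma+\mathcal M\sigma)(\Psi(\xi))>M\}\big|\preceq|\sigma|(\mathbb C)/M .$$

*(v) $\displaystyle\limsup_{\delta\to0}\ \sup_{\zeta\in\mathbb C}\int_{\Gamma_*}\Pi_\delta(\zeta-x)\,ds(x)\le1$.*

**Proof.** The limits and bounds in (i) and (ii) hold pointwise almost everywhere. For (ii) this follows from rectifiability and the differentiation theorem for measures [14]. The theorems of Egorov and Lusin make them uniform, and make $\mu'$ and $V$ continuous, on compact sets of nearly full length. By (2.1) we may remove from $\Gamma_*$ the image of the part of $\mathbb T$ where (i) is not available. We may also assume that $\Gamma_*$ lies in finitely many Lipschitz graphs.

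If $\xi\in E_*$ and $x=\Psi(\xi)$, then images of Stolz angles at $\xi$ contain truncated sectors with vertex $x$, axis $\xi\Psi'(\xi)$, and any opening less than $\pi$ [15, §4.3]. These sectors miss $\Gamma$, so by (ii) the axis is normal to $\tau(x)$. Sectors coming from different preimages are disjoint near $x$. This gives (iii).

On a Lipschitz graph, $\mathcal C_*$ and $\mathcal M$ map finite measures in the plane boundedly into weak $L^1$. This is the theorem of Calderón and Coifman–McIntosh–Meyer; see [21, Chapters 2, 3]. Together with (2.1), (i) and (iii), it gives (iv).

By (ii), $|\Gamma\cap D(\zeta,r)|\le(2+o(1))r$ as $r\to0$, uniformly over the disks that meet $\Gamma_*$. Since
$$\int_{\Gamma_*}\Pi_\delta(\zeta-x)\,ds(x)=\int_0^\infty|\Gamma_*\cap D(\zeta,r)|\,\frac{2\delta r\,dr}{\pi(r^2+\delta^2)^2},$$
we obtain (v). $\square$

We call such sets $\Gamma_*$ and $E_*$ *admissible*. By (i) and (2.2),
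$$|\Psi(w)-\Psi(\xi)|\asymp d(\Psi(w),K)\asymp|w|-1,\qquad \xi\in E_*,\ w\in\Delta(\xi). \tag{2.3}$$
Let $\sigma$ be carried by $K$. Splitting the integral $\mathcal C\sigma(\Psi(w))$ at distance $2|\Psi(w)-\Psi(\xi)|$ from $\Psi(\xi)$, we get
$$\sup_{w\in\Delta(\xi)}|\mathcal C\sigma(\Psi(w))|\preceq(\mathcal C_*\sigma+\mathcal M\sigma)(\Psi(\xi)),\qquad\xi\in E_*. \tag{2.4}$$

By the Hahn–Banach theorem there is a complex measure $\nu_n$ on $K$ such that
$$\int z^j\,d\nu_n=0\quad(0\le j<n),\qquad\int z^n\,d\nu_n=t_n,\qquad\Big|\int F\,d\nu_n\Big|\le\|F\|$$
for continuous $F$. Let $1/p+1/q=1$.

If $p<\infty$, then $\nu_n=\phi_n\mu$ with $\|\phi_n\|_{L^q(\mu)}\le1$. Put $\beta_n:=|\phi_n|^q\mu$ if $p>1$, and $\beta_n:=0$ if $p=1$. By Young's inequality, for every Borel function $F$,
$$|F|\,|\nu_n|\le\tfrac1p|F|^p\mu+\tfrac1q\beta_n . \tag{2.5}$$
If $p=\infty$, we approximate $W$ from above by positive continuous functions and find a positive measure $\beta_n$ on $\Gamma$ with
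$$|\nu_n|=W\beta_n . \tag{2.6}$$
In all cases $\beta_n(\mathbb C)\le1$ and $|\nu_n|(\mathbb C)\preceq1$.

Let $v_n:=\mathcal C\nu_n$, so that $v_n(z)=t_nz^{-n-1}+\cdots$ at infinity. Integrating $(P(z)-P(\zeta))/(z-\zeta)$ against $\nu_n$, we obtain
$$Pv_n=\mathrm{const}+\mathcal C(P\nu_n),\qquad P\in\mathbf P_{n+1}. \tag{2.7}$$
The constant is zero if $P\in\mathbf P_n$.

**Lemma 2.** *Let $E_*$ be admissible. There are $c_1,c_2,c_3$ such that for $\xi\in E_*$ and $c_1/n\le\delta\le1$,*
$$|v_n(\Psi((1+\delta)\xi))|\le c_2e^{-c_3n\delta}\,\mathcal M\nu_n(\Psi(\xi)).$$

**Proof.** Let $\zeta:=\Psi((1+\delta)\xi)$ and $d:=d(\zeta,K)\asymp\delta$. For an integer $N\ge2$, let $\tilde\zeta:=\Psi((1+1/N)\Phi(\zeta))$. The Dzjadyk kernel is a polynomial $k_N$ of degree less than $10N$ satisfying
$$\Big|\frac1{\zeta-z}-k_N(z)\Big|\le c\,\frac{|\tilde\zeta-\zeta|^2}{|\zeta-z|\,|\tilde\zeta-z|^2}\Big(1+\Big|\frac{\zeta-z}{\tilde\zeta-z}\Big|\Big)^2,\qquad z\in K,$$
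with $c=c(K)$; see [3, p. 389, Theorem 2.4] or [2, (2.3)].

By Lemma 1(i), $|\tilde\zeta-\zeta|\preceq1/N$. Take $N:=\lceil A/\delta\rceil$ with a large constant $A$. Then $Q(z):=1-(\zeta-z)k_N(z)$ has degree at most $20A/\delta$, and
$$Q(\zeta)=1,\qquad |Q(z)|\le\frac{d}{2|\zeta-z|}\le\frac12\quad(z\in K).$$
Let $c_1:=20A$ and $j:=\lfloor n\delta/c_1\rfloor\ge1$. By (2.7) with $P=Q^j$, and by (2.3),
$$|v_n(\zeta)|=|\mathcal C(Q^j\nu_n)(\zeta)|\le2^{-j}\int\frac{d}{|\zeta-z|^2}\,d|\nu_n|(z)\preceq2^{-j}\mathcal M\nu_n(\Psi(\xi)).\qquad\square$$

## 3. Polynomials near a typical boundary point

We begin with an inequality for the limits that arise after rescaling. For a measure $\lambda$ on $\mathbb R$ with $\int(1+t^2)^{-1}d|\lambda|<\infty$, put
$$\mathcal C_0\lambda(z):=\int\Big(\frac1{z-t}-\frac1{i-t}\Big)d\lambda(t),\qquad z\notin\mathbb R .$$

**Lemma 3.** *Let $M\ge1$. Let $f$ be an entire function, $\lambda$ a locally finite complex measure on $\mathbb R$, and $h=a+\mathcal C_0\lambda$ with $|a|\le M$. Suppose that*
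$$|f(z)|\le Me^{M|z|},\qquad\int_{-R}^R|f|\,dt\le MR,\qquad|\lambda|([-R,R])\le MR\quad(R\ge1),$$
*and that $\int|f(t+s)|(1+t^2)^{-1}d|\lambda|(t)<\infty$ for every real $s$. Suppose also that*
$$h(iy)=O(e^{-y/M})\quad(y\to+\infty),\qquad(fh)(iy)=O(|y|)\quad(y\to\pm\infty).$$
*Then for every $y\ge8\pi M$ there is $s\in[0,2\pi M]$ such that*
$$|(fh)(iy)|+|(fh)(-iy)|\le2\pi\int\Pi_y(t)|f(t+s)|\,d|\lambda|(t)+c\,\frac{\log y}y, \tag{3.1}$$
*where $c$ depends only on $M$.*

**Proof.** We may assume that $f\not\equiv0$. Constants in this proof depend only on $M$.

We use two standard facts about a function $F\not\equiv0$ of bounded type in a half-plane $\Im z>a_0$, analytic on its closure ([5, §§9–10], [10, Chapter III]). First, the mean type $\kappa_+(F):=\limsup_{y\to+\infty}y^{-1}\log|F(iy)|$ is finite and is additive under multiplication. Second, $|F(z)|e^{-\kappa_+(F)(\Im z-a_0)}$ does not exceed the Poisson integral of $|F|$ over the boundary line. The same holds in lower half-planes, with mean type $\kappa_-$.

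By Krein's theorem, $f$ is of bounded type in both half-planes. The definition of $h$ gives
$$|h(z)|\preceq\frac{(1+|z|)^2}{|\Im z|},\qquad\int_{-R}^R|h(x\pm i)|\,dx\preceq R\log R\quad(R\ge2);$$
for the second bound, split the integral defining $h$ at $|t|=2R$. Hence $h$ is of bounded type for $\pm\Im z>1$, and $\kappa_\pm(h)\le0$. Put
$$b_\pm:=\min\{M,-\kappa_\pm(h)\},$$
with $b_\pm:=M$ if $h$ vanishes identically in that half-plane. Since $\kappa_\pm(fh)\le0$ and $\kappa_\pm(f)\le M$, we have
$$\kappa_\pm(f)\le b_\pm,\qquad\kappa_\pm(h)\le-b_\pm,\qquad b_++b_-\ge1/M .$$
The Poisson estimates now give, for $\pm\Im z\ge2$,
$$|f(z)|\preceq(1+|z|)^2e^{b_\pm|\Im z|},\qquad|h(z)|\preceq(1+|z|)^2e^{-b_\pm|\Im z|}. \tag{3.2}$$
Near the imaginary axis they give, for $y\ge8\pi M$,
$$|f(z)|\preceq e^{b_\pm|\Im z|}\ \text{ in }D(\pm iy,y/2),\qquad|h(\pm iy)|\preceq e^{-b_\pm y}\log y . \tag{3.3}$$

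Let $0\le s\le2\pi M$ and $\chi_s(z):=f(z+s)h(z)$. By (3.3) and Cauchy's estimate for the derivative of $f(z)e^{\pm ib_\pm z}$,
$$\big|\chi_s(\pm iy)-e^{\mp ib_\pm s}(fh)(\pm iy)\big|\preceq\frac{\log y}y . \tag{3.4}$$

The function $G:=\chi_s-\mathcal C_0(f(\cdot+s)\lambda)$ has zero distributional $\bar\partial$-derivative, so it is entire. By (3.2) it grows at most polynomially for $|\Im z|\ge2$. In the strip $|\Im z|\le2$ it is $O(e^{c|z|}/|\Im z|)$. By the subharmonicity of $\log|G|$, it is then $O(e^{c|z|})$ there. The Phragmén–Lindelöf principle shows that $G$ is a polynomial. By (3.3) and dominated convergence, $G(iy)=o(y)$. Thus $G$ is constant, and
$$\chi_s(iy)-\chi_s(-iy)=-2\pi i\int\Pi_y(t)f(t+s)\,d\lambda(t). \tag{3.5}$$

Since $b_++b_-\ge1/M$, we can choose $s\in[0,2\pi M]$ so that
$$\big|e^{-ib_+s}(fh)(iy)-e^{ib_-s}(fh)(-iy)\big|=|(fh)(iy)|+|(fh)(-iy)| .$$
For this $s$, (3.4) and (3.5) imply (3.1). $\square$

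Now let $n$ run through an infinite set of integers, and let
$$P_n\in\mathbf P_{n+1},\qquad\|VP_n\|\le1,\qquad\psi_n:=P_nv_n . \tag{3.6}$$

**Lemma 4.** *For every $\eta>0$ there are an admissible set $E_*$, compact sets $E_n\subset E_*$ with $|\mathbb T\setminus E_n|<\eta$, and a positive step function $\rho$ on $\mathbb T$, such that the points*
$$z_n(\xi):=\Psi\big((1+\rho(\xi)/n)\xi\big)$$
*satisfy*
$$\limsup_{n\to\infty}\int_{E_n}|\psi_n(z_n(\xi))|\,V(\Psi(\xi))\,|\Psi'(\xi)|\,|d\xi|\le2\pi+\eta . \tag{3.7}$$

**Proof.** *Step 1: the sets $E_n$.* Choose an admissible $E_*$ with $|\mathbb T\setminus E_*|<\eta/2$. Put
$$m_n:=\tfrac1p|P_n|^p\mu_V+\tfrac1q\beta_n\quad(p<\infty),\qquad m_n:=\beta_n\quad(p=\infty).$$
By (2.5), (2.6) and (3.6), $m_n(\mathbb C)\le1$ and $V|P_n\nu_n|\le m_n$.

For $M\ge1$, let $\varrho_n$ be the Riesz measure of $\log^+(|P_n|/M)$. Its mass is at most $n+1$. Let $\Gamma_n$ be the compact set of all $x\in\Gamma_*$ with
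$$|P_n(x)|\le M,\qquad\mathcal M\big(|\nu_n|+m_n+|P_n|\mu_V+\varrho_n/n\big)(x)\le M, \tag{3.8}$$
and let $E_n:=\mathbb T\cap\Psi^{-1}(\Gamma_n)$. We have $\int_{\Gamma_*}|P_n|\,ds\preceq\int|P_n|\,d\mu_V\preceq1$. Hence, by Lemma 1(iv), $|E_*\setminus E_n|\le c/M$ with $c$ independent of $M$. Fix $M$ so that $|\mathbb T\setminus E_n|<\eta$.

Let $y$ be large. Since $\Psi'$ is continuous on $E_*$, there is a positive step function $\rho$ with
$$\big|\,\rho(\xi)|\Psi'(\xi)|-y\,\big|\le1,\qquad\xi\in E_* .$$
The constants below may depend on $\Gamma_*$ and $M$, but not on $y$ or $\rho$. We claim that for all large $n$ and all $x\in\Gamma_n$,
$$V(x)\sum_{\Psi(\xi)=x}|\psi_n(z_n(\xi))|\le2\pi e^{c/y}\int\Pi_{y/n}(\zeta-x)\,dm_n(\zeta)+c\,\frac{\log y}y . \tag{3.9}$$
Granting this, integrate over $\Gamma_n$ and use (2.1) and Lemma 1(v). The upper limit in (3.7) is then at most $2\pi e^{c/y}+c|\Gamma|y^{-1}\log y$. For large $y$ this is less than $2\pi+\eta$.

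To prove (3.9), it is enough to take arbitrary points $x_n\in\Gamma_n$ and prove the corresponding inequality in the limit along some subsequence. We therefore pass to subsequences freely, and assume that $x_n\to x_0\in\Gamma_*$.

*Step 2: rescaling.* Choose a preimage $\xi_n$ of $x_n$. Choose the sign of $\tau_n=\tau(x_n)$ so that $\xi_n\Psi'(\xi_n)=i\tau_n|\Psi'(\xi_n)|$. Put
$$f_n(z):=P_n(x_n+\tau_nz/n),\qquad h_n(z):=v_n(x_n+\tau_nz/n),\qquad\lambda_n:=\nu_n^{n,x_n}/\tau_n .$$
Then $h_n=\mathcal C\lambda_n$, and by (2.7), $f_nh_n=\mathrm{const}+\mathcal C(f_n\lambda_n)$.

The nonnegative subharmonic function $\log^+(|P_n|/M)$ vanishes at $x_n$. By Jensen's formula and (3.8), its mean over the circle of radius $r$ about $x_n$ is at most $Mnr$. Hence it is at most $3Mnr$ in $D(x_n,r/2)$, and
$$|f_n(z)|\le Me^{6M|z|}.$$
Also by (3.8), the measures $|\lambda_n|$, $|f_n\lambda_n|$, $m_n^{n,x_n}$ and $\beta_n^{n,x_n}$ give mass $\preceq R$ to $D(0,R)$ for every $R>0$.

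So we may assume that $f_n\to f$ locally uniformly, and that $\lambda_n\to\lambda$ and $\beta_n^{n,x_n}\to\beta$ vaguely. Lemma 1(ii), (3.8) and the positivity of $\mu_V'$ on $\Gamma_*$ give $\int_{-R}^R|f|\,dt\preceq R$.

For real $s$ define
$$m^{(s)}:=\tfrac1p\mu'(x_0)|V(x_0)f(t+s)|^p\,dt+\tfrac1q\beta\quad(p<\infty),\qquad m^{(s)}:=\beta\quad(p=\infty).$$
By Lemma 1(ii), $m_n^{n,x_n}\to m^{(0)}$ vaguely. We assert that $\lambda$ is carried by $\mathbb R$ and that
$$V(x_0)|f(\cdot+s)|\,|\lambda|\le m^{(s)} . \tag{3.10}$$

If $p<\infty$, we rescale (2.5) and pass to the limit. For every continuous $F$ this gives
$$|F||\lambda|\le\tfrac1p\mu'(x_0)|F|^p\,dt+\tfrac1q\beta .$$
Taking $F$ to be a large constant shows that $\lambda$ vanishes off $\mathbb R$. Taking $F=V(x_0)f(\cdot+s)$ gives (3.10).

If $p=\infty$, then (2.6) and the upper semicontinuity of $W$ give $|\lambda|\le W(x_0)\beta$. The inequality $VW|P_n|\le1$ and Lemma 1(ii) give $V(x_0)W(x_0)|f|\le1$ on $\mathbb R$. Finally, $\beta$ is carried by $\mathbb R$. Otherwise the rescaled copies of $\Gamma$ would approach a nonreal point. Being connected, they would have length bounded below near that point, contrary to Lemma 1(ii). So (3.10) holds again.

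*Step 3: the limit of $h_n$.* Let $\Psi(\xi)=x_n$ and $a>0$. By Lemma 1(i), (iii), the rescaled image of $\Psi((1+a/n)\xi)$ is $\pm ia|\Psi'(\xi)|+o(1)$. By (2.2), its distance from the rescaled set $K$ is at least $a|\Psi'(\xi)|/4+o(1)$.

Denote by $w_n(u)$ the point obtained from $\xi=\xi_n$ and $a=u/|\Psi'(\xi_n)|$. Then $w_n(u)\to iu$. By Lemma 2 and (3.8), there is a constant $u_0$ such that
$$\limsup_{n\to\infty}|h_n(w_n(u))|\preceq e^{-cu},\qquad u\ge u_0 .$$
We may assume that $h_n(w_n(u_0))$ converges.

Let $w_n\to w\notin\mathbb R$, where the points $w_n$ keep a positive distance from the rescaled $K$. The difference of the Cauchy kernels at $w_n$ and $w_n(u_0)$ is bounded near that set and is $O(|t|^{-2})$ at infinity. Vague convergence and the linear bounds on the masses therefore give
$$h_n(w_n)\to h(w),\qquad (f_nh_n)(w_n)\to\chi(w),$$
where $h=a_1+\mathcal C_0\lambda$ with $|a_1|\preceq1$, and $\chi=a_2+\mathcal C_0(f\lambda)$.

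In particular, $|h(iu)|\preceq e^{-cu}$ and $(fh)(iu)=\chi(iu)$ for $u\ge u_0$. The function $fh-\chi$ is entire, since its $\bar\partial$-derivative vanishes. Hence $fh=\chi$ in both half-planes. Since $|f\lambda|([-R,R])\preceq R$, we obtain
$$|(fh)'(\pm iu)|\preceq1/u,\qquad u\ge1 . \tag{3.11}$$

*Step 4: conclusion.* By Steps 2 and 3, Lemma 3 applies to $f$, $\lambda$ and $h$, with a constant independent of $y$ and $\rho$.

We may assume that the rescaled points $z_n(\xi)$, $\Psi(\xi)=x_n$, converge. The limit is $iy_+$ for $\xi=\xi_n$, and $-iy_-$ for the second preimage if there is one. Here $|y_\pm-y|\le1$. By (3.11), (3.1) and (3.10), the limit of the left side of (3.9) is at most
$$2\pi\int\Pi_y\,dm^{(s)}+c\,\frac{\log y}y$$
for some $s$ with $0\le s\preceq1$. Since $\Pi_y(t-s)\le e^{s/y}\Pi_y(t)$ for real $t$,
$$\int\Pi_y\,dm^{(s)}\le e^{s/y}\int\Pi_y\,dm^{(0)}\le e^{s/y}\liminf_{n\to\infty}\int\Pi_{y/n}(\zeta-x_n)\,dm_n(\zeta).$$
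After increasing $c$, this proves (3.9). $\square$

## 4. Ratio asymptotics on a rectifiable boundary

Lemma 4 says nothing about $\psi_n$ near a small part of $\Gamma$. On a general rectifiable boundary we have no estimate for $\psi_n$ there. The next lemma shows that this part does not affect the limit.

**Lemma 5.** *In the setting of (3.6), suppose that $\psi_n\to\psi$ locally uniformly in $\Omega$. Then $u:=(\psi\circ\Psi)\Psi'$ belongs to $H^1$, and*
$$\frac1{2\pi}\int_{\mathbb T}|u(\xi)|\,V(\Psi(\xi))\,|d\xi|\le1 . \tag{4.1}$$

**Proof.** By (2.7), $\psi_n=\psi_n(\infty)+\mathcal C\sigma_n$, where $\sigma_n:=P_n\nu_n$. Both $\psi_n(\infty)$ and $|\sigma_n|(\mathbb C)$ are bounded.

*Step 1: $u\in H^1$.* Let $\gamma$ denote analytic capacity. We have $\gamma(X)\le\min\{|X|,\operatorname{diam}X\}$, and $\gamma(X)\ge\frac14\operatorname{diam}X$ for a continuum $X$. Tolsa's theorem [20] states that if a compact set $X$ is a union of Borel sets $X_l$, then $\gamma(X)\le c\sum_l\gamma(X_l)$ with an absolute constant $c$.

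Let $\varphi$ be a Laurent polynomial with $|\varphi|\le1$ on $\mathbb T$. Choose $r>1$ so that $|\varphi|\le2$ for $1\le|w|\le r^2$. Put
$$L:=\{|\Phi|=r\},\qquad U:=K\cup\{|\Phi|<r^2\}.$$
Let $F:=\varphi\circ\Phi$ on $U\setminus K$, and $F:=0$ elsewhere. In this step the constants implied by $\preceq$ do not depend on $\varphi$, nor on the parameters $\varepsilon$ and $\eta$ introduced below.

For small $\varepsilon>0$, take a smooth partition of unity $\{\theta_j\}$ subordinate to the disks $D(a_j,\varepsilon)$, $a_j\in\varepsilon(\mathbb Z+i\mathbb Z)$, with $|\nabla\theta_j|\preceq1/\varepsilon$. Keep only those $j$ for which the disk meets $\Gamma$. Vitushkin's localization operator [9, Chapter VIII] gives functions $F_j$ with
$$|F_j|\preceq1,\qquad F_j(\infty)=0,\qquad\bar\partial F_j=\theta_j\,\bar\partial F .$$
Thus $F-\sum_jF_j$ is analytic in $U$, after a change on a set of area zero.

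Apply Lemma 4 with a number $\eta<1$, to be fixed in a moment. Join the finitely many circular arcs $\{(1+\rho(\xi)/n)\xi\}$ by radial segments. Let $L_n$ be the image of the resulting Jordan curve under $\Psi$. Then $L_n$ surrounds $K$ and tends to $\Gamma$ in the Hausdorff metric. Let $G_n\subset L_n$ be the closure of $z_n(E_n)$. By (3.7) and Lemma 1(i),
$$\limsup_{n\to\infty}\int_{G_n}|\psi_n|\,|dz|\preceq1 . \tag{4.2}$$

The rest of $L_n$ consists of two parts. The images of the radial segments have diameters tending to zero. The other part has length at most
$$2\int_{\mathbb T\setminus E_n}\ \sup_{1<t<2}|\Psi'(t\xi)|\,|d\xi| .$$
Since $\Psi'\in H^1$, this is as small as we please when $\eta$ is small.

For large $n$, each disk $\overline{D(a_j,3\varepsilon)}$ contains a subarc of $L_n$ of diameter at least $\varepsilon$. By Tolsa's theorem we can therefore fix $\eta$ so that, for all large $n$ and all $j$,
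$$\gamma\big(G_n\cap\overline{D(a_j,3\varepsilon)}\big)\ge c\,\varepsilon$$
with an absolute constant $c$.

Let $A_j$ be the Ahlfors function of this set. Then $|A_j|\le1$, $A_j(\infty)=0$, and $|A_j'(\infty)|\ge c\,\varepsilon$. The coefficients of $(z-a_j)^{-l}$, $l=1,2$, in the expansions of $F_j$ and $A_j$ are $\preceq\varepsilon^l$. Hence there is a linear combination $F_{j,n}$ of $A_j$ and $A_j^2$, with bounded coefficients, such that $F_j-F_{j,n}=O(z^{-3})$ at infinity. By the maximum principle,
$$|F_j(z)-F_{j,n}(z)|\preceq\min\{1,\ \varepsilon^3|z-a_j|^{-3}\}.$$
Summing over the lattice, we see that
$$H_n:=F-\sum_j(F_j-F_{j,n})$$
is analytic in $U\setminus G_n$ and satisfies
$$|H_n|\preceq1,\qquad|H_n-F|\preceq\varepsilon/d_0\ \text{ on }L,$$
where $d_0$ is the distance from $L$ to $K$.

Let $H_n^+$ and $H_n^-$ be the boundary values of $H_n$ on $L_n$ from outside and from inside. The function $H_n$ is analytic inside $L_n$, and $\psi_n$ is analytic off $K$. By Cauchy's theorem,
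$$\int_LH_n\psi_n\,dz=2\pi i\int H_n\,d\sigma_n+\int_{G_n}(H_n^+-H_n^-)\psi_n\,dz .$$
By (4.2) the right side is $\preceq1$ for large $n$. Letting $n\to\infty$ and then $\varepsilon\to0$, we obtain
$$\Big|\int_{|w|=r}\varphi(w)u(w)\,dw\Big|=\Big|\int_LF\psi\,dz\Big|\preceq1 .$$
The integral on the left does not depend on $r$. So the Laurent coefficients of $u$ are the Fourier coefficients of a finite measure on $\mathbb T$. Consequently $u$ is the Poisson integral of that measure, and $u\in H^1$.

*Step 2: the inequality (4.1).* By Step 1, $u_0:=\psi\circ\Psi$ has angular limits almost everywhere. Fix an admissible set $E_0\subset\mathbb T$ and a large number $M$. Let $B_n$ be the compact set of those $\xi\in E_0$ for which $|\psi_n\circ\Psi|\le M$ on $\Delta(\xi)$. By (2.4) and Lemma 1(iv),
$$|E_0\setminus B_n|\le c/M,\qquad c=c(E_0).$$
Passing to a subsequence, assume that $1_{\mathbb T\setminus B_n}\to e$ weak-star in $L^\infty(\mathbb T)$. Put
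$$X:=\{\xi\in E_0:e(\xi)\le M^{-3/4}\}.$$
Then $|E_0\setminus X|\le cM^{-1/4}$.

Write $\mathcal P$ for the Poisson integral in $\mathbb D^*$, and let $\Sigma_n:=\bigcup_{\xi\in B_n}\Delta(\xi)$. If $w\in\mathbb D^*\setminus\Sigma_n$, then the arc $\{\xi:|w-\xi|<2(|w|-1)\}$ misses $B_n$. Hence there is an absolute constant $c_0\in(0,1)$ with
$$\mathcal P[1_{\mathbb T\setminus B_n}]\ge c_0\quad\text{in }\mathbb D^*\setminus\Sigma_n . \tag{4.3}$$

Fix $a>0$ and put $u_n(w):=\psi_n(\Psi((1+a/n)w))$. Dilations by factors greater than $1$ map $\Delta(\xi)$ into itself, so $|u_n|\le M$ on $\overline{\Sigma_n}$. The function
$$g_n:=|u_n|^{1/2}1_{B_n}+c_0^{-1}M^{1/2}1_{\mathbb T\setminus B_n}$$
is lower semicontinuous on $\mathbb T$. By (4.3) and the maximum principle,
$$|u_n|^{1/2}\le\mathcal P[g_n]\quad\text{in }\Sigma_n .$$

Pass to a further subsequence along which $|u_n|1_{B_n}\to k_a$ weak-star. By concavity, every weak-star limit of $|u_n|^{1/2}1_{B_n}$ is at most $k_a^{1/2}$. If $\mathcal P[e](w)<c_0$, then $w\in\Sigma_n$ for large $n$, by (4.3). For such $w$ we obtain
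$$|u_0(w)|^{1/2}\le\mathcal P\big[k_a^{1/2}+c_0^{-1}M^{1/2}e\big](w).$$
We may assume that $M^{-3/4}<c_0$. Taking radial limits gives
$$k_a\ge\big(|u_0|^{1/2}-c_0^{-1}M^{-1/4}\big)_+^2\quad\text{almost everywhere on }X. \tag{4.4}$$

Now apply Lemma 4 with an arbitrary $\eta>0$, and use (4.4) for each of the finitely many values $a$ of $\rho$. On $B_n\setminus E_n$ we have $|\psi_n(z_n(\xi))|\le M$. Therefore (3.7) yields
$$\int_X\big(|u_0|^{1/2}-c_0^{-1}M^{-1/4}\big)_+^2\,(V\circ\Psi)\,|\Psi'|\,|d\xi|\le2\pi+\eta+M\sup V\,\sup_{|E|\le\eta}\int_E|\Psi'|\,|d\xi| .$$
The left side does not depend on $\eta$, so it is at most $2\pi$. Let $M\to\infty$, and then let $E_0$ exhaust $\mathbb T$ in measure. Fatou's lemma gives (4.1). $\square$

**Proof of Theorems 1 and 2.** Fix $k\in\{-1,0,1\}$. Put
$$r_n:=\frac{t_n}{t^V_{n+k}},\qquad a_n:=\min\Big\{r_n,\ \frac2{S_V(\infty)}\Big\},\qquad P_n:=\frac{a_n}{t_n}\,T^V_{n+k}.$$
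Then $\|VP_n\|=a_n/r_n\le1$, and $\psi_n=P_nv_n=a_nz^{k-1}+\cdots$ at infinity. By (2.7), the $\psi_n$ form a normal family in $\Omega$.

Consider a subsequence along which $a_n\to a$ and $\psi_n\to\psi$. By Lemma 5, the function
$$Y(w):=w^{1-k}\,S_V(\Psi(w))\,\psi(\Psi(w))\,\Psi'(w)$$
belongs to $H^1$, and
$$aS_V(\infty)=Y(\infty)=\frac1{2\pi}\int_{\mathbb T}Y\,|d\xi|\le\frac1{2\pi}\int_{\mathbb T}|Y|\,|d\xi|\le1 . \tag{4.5}$$
Hence $\limsup r_n\le1/S_V(\infty)$.

The two norms play symmetric roles. Interchanging them, and replacing $V$ by $1/V$ and $k$ by $-k$, gives $\limsup 1/r_n\le S_V(\infty)$. Thus
$$\lim_{n\to\infty}\frac{t^V_{n+k}}{t_n}=S_V(\infty). \tag{4.6}$$

It follows that $a_n=r_n$ for large $n$, and that equality holds throughout (4.5). So $Y\ge0$ almost everywhere on $\mathbb T$. A real-valued $H^1$ boundary function is constant, and therefore $Y\equiv1$. This identifies every limit point of $\psi_n$, and we conclude that
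$$\frac{T^V_{n+k}\,v_n}{t^V_{n+k}}\to\frac{\Phi^{k-1}\Phi'}{S_V}\quad\text{locally uniformly in }\Omega . \tag{4.7}$$

For $V\equiv1$ and $k=0$, (4.7) gives
$$\frac{\Phi\,T_nv_n}{t_n}\to\Phi'. \tag{4.8}$$
Since $\Phi'$ has no zeros in $\Omega$, including at infinity, each compact subset of $\Omega$ is free of zeros of $T_n$ for large $n$. Dividing (4.7) by (4.8) and using (4.6), we obtain
$$\frac{T^V_{n+k}}{\Phi^k\,T_n}\to\frac{S_V(\infty)}{S_V}\quad\text{locally uniformly in }\Omega . \tag{4.9}$$
For $k=0$, (4.6) and (4.9) are Theorem 2. For $V\equiv1$ and $k=1$, they are the ratio asymptotics of Theorem 1.

Finally, let $p<\infty$. Since $\int T_n\,d\nu_n=t_n$, equality holds in Hölder's inequality, and so
$$T_n\nu_n/t_n=t_n^{-p}|T_n|^p\mu .$$
By (2.7) and (4.8), the Cauchy transforms of these probability measures converge in $\Omega$ to $\Phi'/\Phi=\mathcal C\omega$. Every weak-star limit therefore has the same integrals of polynomials as $\omega$. If $\mu$ is carried by $\Gamma$, so is that limit. By the Walsh–Lebesgue theorem [9, Chapter II], real parts of polynomials are dense among the real continuous functions on $\Gamma$. Hence the limit is $\omega$. $\square$
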